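\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\Coh}{{\rm Coh}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\gr}{{\rm gr}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\cone}{{\rm cone}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\hh}{\widehat h}
\newcommand{\kb}{{\mathcal B}}
\newcommand{\kd}{{\mathcal D}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\kh}{{\mathcal H}}
\newcommand{\kk}{{\mathcal K}}
\newcommand{\kn}{{\mathcal N}}
\newcommand{\ko}{{\mathcal O}}
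\newcommand{\kq}{{\mathcal Q}}
\newcommand{\kt}{{\mathcal T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}

\begin{document}

\title[Conormal sheaves and the Bayer--Macr\`i--Toda conjecture]{Conormal sheaves and\\ the Bayer--Macr\`i--Toda conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bogomolov--Gieseker type inequality conjectured by Bayer, Macr\`i and Toda, in its original form and at every volume, for all smooth projective threefolds with nef anticanonical class which contain no surface with big conormal sheaf. When such surfaces exist, the inequality holds with a correction given by their conormal volumes, and the constant is optimal up to a factor of four. We compute the correction for all of Batyrev's Calabi--Yau threefolds. It vanishes for anticanonical divisors in homogeneous fourfolds, for Schoen's threefolds, and for Calabi--Yau threefolds with infinite fundamental group.
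\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Bridgeland's stability conditions \cite{Br} were modelled on the $\Pi$-stability of Douglas \cite{Do}, whose natural home is a Calabi--Yau threefold. As a way of reaching that case, Macr\`i, Mehrotra and Stellari \cite{MMS} proposed to transport stability along faithful functors, such as the pull-back to a finite cover (see also \cite{Pol}). Techniques of this kind have since led to Li's theorem that every smooth projective variety carries stability conditions \cite{Li3}. The stability conditions obtained there lie near the large volume limit.

For threefolds there is a more precise prediction, which makes no assumption on the volume. Let $H$ be an ample divisor on a smooth projective threefold $X$, let $B\in\NS(X)_\QQ+\RR H$, and let $\alpha>0$. These data define a notion of tilt stability, with slope function $\nu_{\alpha,B}$ (see Section \ref{subsec:tilt}).

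\begin{conjecture}\label{conj:BMT}{\bf (\cite{BMT}, Conjecture 1.3.1.)} If $E$ is $\nu_{\alpha,B}$-semistable and $\nu_{\alpha,B}(E)=0$, then
$\ch_3^B(E)\leq\frac{\alpha^2}{6}H^2\ch_1^B(E)$.
\end{conjecture}

The conjecture implies that the central charges $-\int e^{-i\omega}\ch^B$ come from stability conditions for all rational $B$ and all rational ample $\omega$, however small \cite{BMT,BMS}. It holds for Fano threefolds of Picard rank one \cite{Ma,Li1}, for abelian threefolds \cite{MP,BMS} and for threefolds with nef tangent bundle \cite{Ko}. On the other hand, it fails for the blow-up of $\PP^3$ at a point \cite{Sc}, and in fact whenever a divisor can be contracted to a point \cite{MS}. Attention therefore moved to weaker statements. These were first proved in special cases \cite{BMSZ,Li2,FKLR}, and are now known in general: see \cite{CF,OAI} for inequalities at large volume, and \cite{LLPZ} for an inequality with an explicit correction constant.

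This leaves open the question of when the conjecture itself is true, and of what makes it fail. We show that, for Calabi--Yau threefolds among others, only one geometric feature can be responsible.

Let $S\subset X$ be an integral surface, possibly singular, and let $f:Y\to X$ be a resolution of $S$. The \emph{conormal sheaf} $N_f^\vee=\ker(f^*\Omega_X\to\Omega_Y)$ is a line bundle on $Y$. We set
\[
v(S):=\vol(N_f^\vee),\qquad\gamma(X,H):=\sup_S\frac{v(S)}{H^2\cdot S}.
\]
The number $\gamma(X,H)$ is finite. It is zero exactly when no surface in $X$ has big conormal sheaf, a condition which does not involve $H$. Our main result is the following:

\begin{thm}\label{thm:main} Let $(X,H)$ be a smooth polarized threefold such that all quotient sheaves of $T_X$ have non-negative $H$-degree. If $E$ is $\nu_{\alpha,B}$-semistable and $\nu_{\alpha,B}(E)=0$, then
\[
\ch_3^B(E)\leq\frac{\alpha^2+\gamma(X,H)}{6}\,H^2\ch_1^B(E).
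\]
In particular, Conjecture \ref{conj:BMT} holds for $(X,H)$ unless $X$ contains a surface with big conormal sheaf.
\end{thm}

The assumption on $T_X$ is satisfied for every $H$ if $K_X\equiv0$ \cite{Mi}, more generally if $-K_X$ is nef \cite{Ou}, and also if $X$ is toric. A divisor which is contracted to a point has big conormal sheaf, so the theorem accounts for the counterexamples of \cite{Sc,MS}. They also show that $\gamma$ cannot be replaced by $\theta\gamma$ for a constant $\theta<1/4$ (see Section \ref{subsec:further}).

Although $\gamma$ is a supremum over all singular surfaces, it can often be computed in a few lines. This gives our first application:

\begin{thm}\label{thm:list} Conjecture \ref{conj:BMT} holds, for all $H$, $B$ and $\alpha$, on the following threefolds and on their \'etale quotients:
\begin{itemize}
\item[{\rm (i)}] smooth anticanonical divisors in rational homogeneous fourfolds, and smooth Calabi--Yau hypersurfaces contained in the smooth locus of a weighted projective space;
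\item[{\rm (ii)}] Schoen's threefolds, i.e.\ smooth fibre products of two relatively minimal rational elliptic surfaces with section;
\item[{\rm (iii)}] threefolds with $K_X\equiv0$ and infinite fundamental group.
\end{itemize}
\end{thm}

Part (i) includes the quintic, the bicubic in $\PP^2\times\PP^2$ and the tetraquadric in $(\PP^1)^4$. The threefolds in (ii) are simply connected of Picard rank $19$. Part (iii) includes the product of a K3 or Enriques surface with an elliptic curve. The second application concerns the Calabi--Yau threefolds attached by Batyrev \cite{Ba} to four-dimensional reflexive polytopes.

\begin{thm}\label{thm:toric} Let $X$ be a general anticanonical hypersurface in a maximal projective crepant partial resolution of a Gorenstein toric Fano fourfold. Then
\[
\gamma(X,H)=\max_D\frac{\vol(-K_D)}{H^2\cdot D},
\]
where $D$ runs over the components of the intersection of $X$ with the toric boundary. If none of the classes $-K_D$ is big, then Conjecture \ref{conj:BMT} holds on $X$ for all $H$, $B$ and $\alpha$.
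\end{thm}

We do not prove that a surface with big conormal sheaf always produces a counterexample. Nor do we treat threefolds whose tangent bundle has a quotient of negative degree.

Let us outline the proof and say where its ingredients come from. The reduction to $\alpha=0$, and the idea of reading off $\ch_3$ from the cohomology of the pull-backs under a self-map, are due to Bayer, Macr\`i and Stellari \cite{BMS}. The Frobenius morphism $F$ was used for this purpose by H.~Sun \cite{HSun}, for threefolds with vanishing Chern classes. It is also the tool of Li, Liu, Perry and Zhao \cite{LLPZ}, whose paper is the closest to ours. We do not use their results, and we have not compared their constant with $\gamma$. Estimating the instability of $F^*E$ by differentiating with the canonical connection goes back to \cite{MR,SB,La1}.

Under our assumptions $F^*$ need not preserve tilt stability, and we do not try to prove that $F^*E$ has few sections. Instead, we let a section of a negative twist of $F^*E$ generate a subobject of $E$ under differential operators, and we filter by the order of the operators. Apart from boundedly many steps, the graded pieces are supported on surfaces. By Gabber's theorem on characteristic varieties, only the derivative normal to these surfaces survives, so the graded pieces behave like powers of normal sheaves. Their second cohomology is therefore governed by $v(S)$. In this way $F^*$ induces a filtration of $E$ in characteristic zero whose factors satisfy a linear inequality. Stability enters only when we sum over the factors.

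\medskip

The paper is organized in four further sections. In Section \ref{sec:prelim} we review tilt stability and introduce the asymptotic cohomology of Frobenius pull-backs. Section \ref{sec:estimate} contains the main estimate, in positive characteristic. Theorem \ref{thm:main} is deduced from it in Section \ref{sec:proof}, and Theorems \ref{thm:list} and \ref{thm:toric} are proved in Section \ref{sec:CY}.

Varieties are complex unless they are explicitly reduced modulo $p$. Theorem \ref{thm:main} is unaffected by rescaling $H$, so in Sections \ref{sec:prelim}--\ref{sec:proof} we fix $(X,H)$ as in its statement with $H$ very ample. We write $T=T_X$, $\gamma=\gamma(X,H)$ and $x_+=\max\{x,0\}$.

\section{Tilt stability and Frobenius pull-backs}\label{sec:prelim}

This section collects the known results that we use, and sets up the passage between characteristic zero and large positive characteristic.

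\subsection{The framework of Bayer, Macr\`i and Toda}\label{subsec:tilt}~

\medskip

For $E\in\Db(X)$ put $\ch^B(E)=e^{-B}\ch(E)$ and
\[
r(E)=H^3\ch_0^B(E),\quad c(E)=H^2\ch_1^B(E),\quad d(E)=H\ch_2^B(E),\quad e(E)=\ch_3^B(E).
\]
The slope of a sheaf is $\mu=c/r$, with $\mu=+\infty$ for torsion sheaves. We write $\mu^\pm$ for the extreme slopes in the Harder--Narasimhan filtration. The abelian category $\Coh^B(X)$ consists of the complexes $G$ with cohomology in degrees $-1$ and $0$ such that $\mu^+(\kh^{-1}(G))\leq0<\mu^-(\kh^0(G))$. On it we have $c\geq0$, and we define
\[
\nu_{\alpha,B}=\frac{d-\alpha^2r/2}{c},
\]
with value $+\infty$ when $c=0$. An object $E$ is \emph{semistable} if $\nu_{\alpha,B}(A)\leq\nu_{\alpha,B}(E/A)$ for all non-trivial subobjects $A$.

We call a sheaf \emph{small} if its support has dimension at most one. Subobjects and quotients in $\Coh^B(X)$ of a small sheaf are small sheaves. Finally, let $\overline\Delta=c^2-2rd$ and $\DD(E)=R\kh om(E,\ko_X)[1]$.

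\begin{thm}\label{thm:tilt}{\bf (\cite{BMT,BMS}.)}
{\rm (i)} Harder--Narasimhan filtrations for $\nu_{\alpha,B}$ exist, and $\Coh^B(X)$ is noetherian if $B$ is rational. If $G\in\Coh^B(X)$ has $c(G)=0$, then $d(G)-\alpha^2r(G)/2\geq0$.

{\rm (ii)} If $E$ is $\nu_{\alpha,B}$-semistable of finite slope, there is a triangle $E'\to\DD(E)\to Z[-1]$, where $E'$ is $\nu_{\alpha,-B}$-semistable and $Z$ is a sheaf of finite length.

{\rm (iii)} Write $B=B_0+\beta H$ with $B_0$ rational and fixed, and let $(\beta,\alpha)$ vary. Let $E$ be semistable of slope $0$ at $(\beta,\alpha)$. Then $\overline\Delta(E)\geq0$, and $E$ is semistable along the open semicircle with centre $(\beta,0)$ and radius $\alpha$. If $E$ ceases to be semistable as we move along the curve $\nu_{\alpha,B}(E)=0$, then at the last point where it is semistable it has a finite filtration with semistable factors of slope $0$ and strictly smaller $\overline\Delta$.
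\end{thm}

For (i) see \cite[Sect.\ 3.2]{BMT} and \cite[Sect.\ 2]{BMS}, and for (ii) see \cite[Prop.\ 5.1.3]{BMT}. Part (iii) summarizes the facts from \cite[Sects.\ 3--4]{BMS} used in the proof of \cite[Thm.\ 5.4]{BMS}.

The next construction works over any algebraically closed field.

\begin{remark}\label{rmk:pres} Let $G\in\Coh^B(X)$. For $m\gg0$ there is a morphism $P=\ko_X(-m)^{\oplus l}\to G$ which is surjective on $\kh^0$. Every quotient $R$ of $G$ in $\Coh^B(X)$ is then the cone of a map $U_R\to P$. Here $U_R$ is an extension of a subsheaf of $P$ by $\kh^{-1}(R)$, so it is a torsion-free sheaf with $\mu^+(U_R)\leq\max\{0,\mu(P)\}$. Put $R^\sharp=\cone(U_R^{\vee\vee}\to P)$. Then $\kh^{-1}(R^\sharp)=\kh^{-1}(R)^{\vee\vee}$, and $\kh^0(R^\sharp)$ is a quotient of $\kh^0(R)$. Hence there is an exact sequence in $\Coh^B(X)$
\[
0\to U_R^{\vee\vee}/U_R\to R\to R^\sharp\to0,
\]
whose first term is small. In particular $U_R$ is reflexive if $R$ has no non-zero small subobject.
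\end{remark}

\subsection{Conormal volumes}\label{subsec:vol}~

\medskip

Recall that the volume of a line bundle $M$ on a smooth projective surface is $\limsup 2h^0(M^j)/j^2$. We have
\begin{equation}\label{eq:vol}
\vol(M)=\inf_A\frac{(M\cdot A)_+^2}{A^2},
\end{equation}
where $A$ runs over the very ample classes, or equivalently over the nef and big ones. For $M$ big this follows from the Zariski decomposition and the Hodge index theorem. It extends to pseudoeffective $M$ by continuity, and otherwise both sides vanish.

If we blow up a resolution $f:Y\to X$ of a surface $S$, the conormal sheaf changes from its pull-back by an effective exceptional divisor. So $v(S)$ does not depend on the resolution. From now on we choose $Y$ so that $f^*T\to N_f$ is surjective. Fix an integer $a\geq1$ such that $T(a)$ is globally generated. Then $N_f(a)$ has a non-zero section, and therefore $v(S)\leq a^2H^2\cdot S$. Thus $\gamma\leq a^2$.

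\subsection{Reduction modulo $p$}\label{subsec:modp}~

\medskip

Fix a divisor $D_0$ and an integer $q\geq1$. We only consider classes $B=\pm D_0/q+\beta H$, with $\beta\in\RR$. Let $\Lambda\subset\CC$ be a finitely generated ring over which $X$, $H$ and $D_0$ are defined, and fix a non-principal ultrafilter on the set of primes. The words \emph{almost all} and all limits in $p$ refer to this ultrafilter, and constants are always independent of $p$.

Since $\Lambda$ is countable, we can choose homomorphisms $\Lambda\to\overline\FF_p$, for $p\gg0$, which embed $\Lambda$ in the ultraproduct of the fields $\overline\FF_p$. This ultraproduct is algebraically closed, of characteristic zero and of the cardinality of the continuum. We may therefore identify it with $\CC$, as a $\Lambda$-algebra. Any scheme, complex or morphism of finite type over $\CC$ now has reductions modulo almost all $p$, which we denote by a subscript $p$. Conversely, a sequence of $\overline\FF_p$-points of a scheme of finite type over $\Lambda$ defines a $\CC$-point. So sheaves on the $X_p$ taken from a bounded family, and morphisms between them, are reductions of sheaves and morphisms on $X$.

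By openness of slope semistability, reduction preserves $\mu^\pm$ for almost all $p$. Hence $G$ lies in $\Coh^B(X)$ if and only if $G_p$ lies in $\Coh^B(X_p)$ for almost all $p$. Let $F$ be the absolute Frobenius of $X_p$. We need three results, in which slopes are taken with $B=0$.

\begin{itemize}
\item[(P1)] Since $\mu^-(T_p)\geq0$, semistable sheaves on $X_p$ are strongly semistable \cite[Thm.\ 2.1]{MR}. Thus $\mu^\pm(F^*A)=p\mu^\pm(A)$. Moreover $\mu^-(A\otimes A')=\mu^-(A)+\mu^-(A')$ for $A'$ locally free, by the theorem of Ramanan and Ramanathan (see \cite[Thm.\ 6.1]{La1}).
\item[(P2)] A torsion-free sheaf $A$ on a smooth $n$-fold with very ample class $H$ satisfies $h^0(A)\leq\rk(A)\,H^n(\mu^+(A)+C)_+^n/n!$, where $C$ depends only on $n$ and $\rk A$ \cite[Thm.\ 3.3]{La2}.
\item[(P3)] Put $\chi_2(A)=\chi(A)-\chi(A(-1))$. The reflexive sheaves on the $X_p$ with bounded rank and degree, with $\mu^+$ bounded above and with $\chi_2$ bounded below form a bounded family \cite[Thm.\ 4.4 and Addendum]{La1}.
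\end{itemize}

For $B=\pm D_0/q+\beta H$ let $L_p(B)=\ko_{X_p}(\pm\lfloor p/q\rfloor D_0+\lfloor p\beta\rfloor H)$. Its class differs from $pB$ by a bounded amount. The following definition is an analogue of the cohomological rank functions of \cite{JP}.

\begin{definition} For $E\in\Db(X)$ and $s\in\RR$ we set
\[
\hh^i_B(E,s):=\lim_p p^{-3}\,h^i\bigl(X_p,F^*E_p\otimes L_p(B+sH)^{-1}\bigr).
\]
We omit $B$ when it is clear from the context.
\end{definition}

\begin{lem}\label{lem:hh} {\rm (i)} The functions $\hh^i(E,s)$ are finite, continuous in $s$, and subadditive on distinguished triangles.

{\rm (ii)} $\sum_i(-1)^i\hh^i(E,s)=e(E)-sd(E)+\frac{s^2}{2}c(E)-\frac{s^3}{6}r(E)$.

{\rm (iii)} $\hh^i_{-B}(\DD(E),s)=\hh^{2-i}_B(E,-s)$.

{\rm (iv)} Let $G\in\Coh^B(X)$. Then $\hh^i(G,s)=0$ if $i\notin[-1,3]$, if $i=-1$ and $s\geq0$, or if $i=3$ and $s\leq0$. If $c(G)=0$, then $\hh^2(G,0)=0$.

{\rm (v)} Let $G\in\Coh^B(X)$. Then $\hh^2(G,s)=0$ for $s\ll0$. If $G$ has no non-zero small subobject, then $\hh^0(G,s)=0$ for $s\gg0$.
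\end{lem}

\begin{proof} The object $E$ is a direct summand of a bounded complex of sums of line bundles $\ko_X(m)$, and $F^*\ko(m)=\ko(pm)$. On the reduction of a fixed smooth surface, a line bundle whose class is $O(p)$ has cohomology of dimension $O(p^2)$: use (P2) for $h^0$ and $h^2$, and Riemann--Roch for $h^1$. So twisting $F^*E_p\otimes L_p(B+sH)^{-1}$ by a fixed smooth divisor changes each $h^i$ by $O(p^2)$, locally uniformly in $s$. This gives continuity. It also gives finiteness, because for $E=\ko_X(m)$ and $s\ll0$ we can use Riemann--Roch and Serre vanishing, which is uniform in $p$. Subadditivity is clear. Part (ii) follows from Riemann--Roch, as $\ch_i(F^*E_p)=p^i\ch_i(E_p)$. Part (iii) is Serre duality, since a fixed line bundle does not affect the limit.

The vanishings in (iv) with $i=-1,3$ and $s\neq0$ follow from (P1), Serre duality and a comparison of slopes. The case $s=0$ follows by continuity. If $c(G)=0$, then $\kh^0(G)$ is small and $\kh^{-1}(G)$ is zero or semistable of slope $0$. So $\hh^2(G,0)\leq\hh^3(\kh^{-1}(G),0)=0$ in the same way.

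For the first claim in (v), apply Serre vanishing to a left resolution of $G$ by sums of line bundles $\ko_X(m)$. For the second, write $G=\cone(U_G\to P)$ as in Remark \ref{rmk:pres}. Being reflexive, $U_G$ is the kernel of a map between two such sums. For $s\gg0$ the corresponding twisted Frobenius pull-backs of these sums, and of $P$, have no $H^0$ and no $H^1$. The claim follows.
\end{proof}

The functor $F^*$ has the exact left adjoint $F_!=F_*(-\otimes\omega_{X_p}^{1-p})$. Let $\kd$ be the sheaf of $\ko_{X_p}^p$-linear differential operators on $\ko_{X_p}$. By Cartier descent \cite[Thm.\ 5.1]{Ka}, $F^*$ identifies $\ko_{X_p}$-modules with $\kd$-modules. Comparing adjoints, we get $F^*F_!L=\kd\otimes L$, with the canonical connection $\nabla$ acting by left multiplication. The order filtration of $\kd$ (compare \cite{XSun}) has graded ring
\[
\Sigma=\bigoplus_{k=0}^{3(p-1)}\Sigma_k=\Sym(T_p)/(\xi^p:\xi\in T_p).
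\]
Let $L=L_p(B+\tau H)$ with $\tau>0$. Each $\Sigma_k$ is a quotient of $T_p^{\otimes k}$, so (P1) gives
\begin{equation}\label{eq:slope}
\mu^-(F_!L)\geq\tau-O(1/p)
\end{equation}
for the slope twisted by $B$. In particular $F_!L\in\Coh^B(X_p)$.

\section{Objects generated by one section}\label{sec:estimate}

A quotient $Q$ of $F_!L$ should be thought of as an object such that $F^*Q$ is generated under differentiation by one map $L\to F^*Q$. The purpose of this section is to bound the second cohomology of such objects.

\begin{prop}\label{prop:key} Let $0<s<\tau$, $L=L_p(B+\tau H)$ and $L'=L_p(B+sH)$. For almost all $p$, let $Q_p$ be a quotient of $F_!L$ in $\Coh^B(X_p)$. Assume that $r=r(Q_p)$ and $c=c(Q_p)$ do not depend on $p$. Then
\[
\lim_p p^{-3}\,h^2(F^*Q_p\otimes L'^{-1})\leq\frac{s^2}{6}(c-sr)+\frac{\gamma}{6}\,c.
\]
\end{prop}

The objects $Q_p$ are not assumed to be bounded. In the rest of the section we work on $X_p$, for almost all $p$, and usually drop the index $p$. We write $h(A)=h^2(A\otimes L'^{-1})$. Slopes are now twisted by $pB$, and $\tilde c=H^2\ch_1^{pB}$. Thus $\tilde c(F^*Q)=pc$ and $\mu(L)=p\tau+O(1)$. Moreover $L\otimes L'^{-1}=\ko(n)$ with $n=(\tau-s)p+O(1)$.

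We shall often use that $H^2$ is right exact on torsion sheaves and vanishes on small sheaves.

\subsection{The order filtration}\label{subsec:order}~

\medskip

The kernel of $F_!L\to Q$ in $\Coh^B(X_p)$ is a sheaf. Let $W$ be its Frobenius pull-back, and let $M=F^*F_!L$. Then $\mu^-(W)>0$, and $F^*Q$ is the cone of a horizontal map $\varphi:W\to M$. Let $M_k\subseteq M$ be the order filtration, so that $M_{-1}=0$ and $\gr_kM=\Sigma_k\otimes L$.

Put $W_k=\varphi^{-1}(M_k)$, and let $W_k^+\subseteq W_k$ be the largest subsheaf with $\mu^->0$. The quotient $W_k/W_k^+$ is torsion-free with $\mu^+\leq0$. The $W_k^+$ increase with $k$ and exhaust $W$. Also $W_{-1}^+=0$, because $W_{-1}=F^*\kh^{-1}(Q)$. Therefore $F^*Q$ is an iterated extension of the complexes
\[
G_k:=\cone(\gr_kW^+\to\gr_kM),\qquad0\leq k\leq3(p-1).
\]
We set $J_k=\kh^0(G_k)$ and $V_k=\kh^{-1}(G_k)$, and call $k$ \emph{exceptional} if $V_k\neq0$.

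\begin{lem}\label{lem:filt} {\rm (i)} The connection maps $W_k^+$ to $W_{k+1}^+\otimes\Omega$. Hence it induces maps of complexes $T\otimes G_k\to G_{k+1}$, and $J=\bigoplus J_k$ is a quotient of the graded $\Sigma$-module $\Sigma\otimes L$.

{\rm (ii)} Each $G_k$ lies in $\Coh^{pB}(X_p)$.

{\rm (iii)} There is an integer $b$, independent of $p$, with $\sum\rk J_k<b$ and $\sum\rk V_k<b$. In particular fewer than $b$ indices are exceptional, and $J_k$ is torsion for $k\geq b$.

{\rm (iv)} For $k\geq b$ let $\delta_k=H^2\ch_1(J_k)$. Then $\sum\delta_k\leq pc$, and $\delta_k\leq8pc/k$ for $k\geq2b$.
\end{lem}

\begin{proof} The connection induces an $\ko$-linear map $T\otimes W_k^+\to W_{k+1}/W_{k+1}^+$. By (P1) its source has $\mu^->0$, so it vanishes. This proves (i).

The sheaf $V_k=(W_k^+\cap W_{k-1})/W_{k-1}^+$ embeds in $W_{k-1}/W_{k-1}^+$, and $J_k$ is a quotient of $T^{\otimes k}\otimes L$. This proves (ii), and shows that
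\[
\tilde c(G_k)\geq\tilde c(J_k)\geq\mu(L)\,r(J_k)\geq0.
\]
Since $\sum\tilde c(G_k)=pc$, the sum $\sum\rk J_k$ is bounded, and then so is $\sum\rk V_k=\sum\rk J_k-\rk Q$. If $J_k$ is torsion then so is $J_{k+1}$, by (i). We get (iii) and the first half of (iv).

For a graded quotient of a polynomial ring in three variables over a field, the dimension in degree $k$ divided by $\binom{k+2}{2}$ does not increase with $k$, by Macaulay's theorem. Let $t$ be a uniformizer at the generic point of a surface. The modules $t^iJ/t^{i+1}J$ are such quotients over the residue field. Summing over $i$ and over all surfaces, we see that $\delta_k/\binom{k+2}{2}$ does not increase for $k\geq b$. So $\delta_{k'}\geq\delta_k/4$ for $k/2\leq k'\leq k$, which gives $k\delta_k/8\leq pc$.
\end{proof}

Fix an integer $k_1\geq2b$ with $8c/k_1\leq(\tau-s)/4$, and put $\varepsilon=(\tau-s)/(4a)$. There are boundedly many exceptional indices. So we can choose integers $k_0=k_0(p)\in[\varepsilon p,2\varepsilon p]$ whose distance from all of them tends to infinity with $p$. Notice that $\delta_k$ is bounded for $k\geq k_0/2$.

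\begin{lem}\label{lem:crude} Fix $j\geq0$. Then $h(T^{\otimes j}\otimes J_k)$ vanishes for $k_1\leq k<k_0$, and it is $O(p^2)$ uniformly for $k\geq k_0$.
\end{lem}

\begin{proof} Since $T^{\otimes j}$ is a quotient of a fixed number of copies of $\ko(-aj)$, it suffices to bound $h^2(A)$ for $A=J_k\otimes L'^{-1}(-aj)$. This sheaf is a quotient of a sum of copies of $\ko(m)$, where $m=n-a(k+j)$. We may divide $A$ by its maximal small subsheaf. It is then annihilated by the equation of a divisor $Z\in|\delta_kH|$, and it is generated outside a curve by at most $\delta_k$ of the copies of $\ko(m)$. Hence $h^2(A)\leq\delta_k\,h^2(\ko_Z(m))$.

If $k_1\leq k<k_0$, then $m-\delta_k\geq(\tau-s)p/4-O(1)$, and $h^2(\ko_Z(m))=0$ by Serre vanishing on $X_p$. If $k\geq k_0$, then $\delta_k$ is bounded and $m=O(p)$, so $h^2(\ko_Z(m))=O(p^2)$.
\end{proof}

\subsection{Only the normal derivative survives}\label{subsec:normal}~

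\medskip

Next we need a precise bound for $k\geq k_0$. It rests on the following algebraic form of the involutivity of characteristic varieties.

\begin{thm}\label{thm:gabber}{\bf (\cite{Ga}, Theorem II.)} Let $\kb$ be a $\QQ$-algebra with a central element $\hbar$ whose annihilator is $\hbar\kb$. Assume that $\kb/\hbar\kb$ is commutative and noetherian, and give it the Poisson bracket $\hbar^{-1}[-,-]$. Let $U$ be a finitely generated $\kb$-module on which $\ker\hbar=\hbar U$. Then the radical of the annihilator of $U/\hbar U$ is closed under the bracket.
\end{thm}

\begin{lem}\label{lem:nilp} Let $S\subset X$ be an integral surface, and let $t,x,y$ be \'etale coordinates at its generic point, with $t$ an equation of $S$. Let $\xi_t,\xi_x,\xi_y$ be the corresponding basis of $T$. There is an integer $l$ such that, for almost all $p$, the elements $t^l$, $\xi_x^l$ and $\xi_y^l$ annihilate $\bigoplus_{k\geq k_0}J_k$ at the generic point of $S_p$.
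\end{lem}

\begin{proof} We localize all sheaves at the generic point of $S_p$. By Lemma \ref{lem:filt}(i) it is enough to annihilate $J_{k_0}$. The lengths of the $J_k$ with $k\geq k_0/2$ are bounded, which settles the case of $t$.

Put $U_k=M_k/(M_{k-2}+\varphi(W_k^+))$. If $k$ is not exceptional, there is an exact sequence
\[
0\to J_{k-1}\to U_k\to J_k\to0.
\]
The connection gives commuting operators $\xi_t,\xi_x,\xi_y:U_k\to U_{k+1}$. The inclusion $M_k\subseteq M_{k+1}$ gives an operator $\hbar:U_k\to J_k\to U_{k+1}$. For a function $g$ we have $[\xi_t,g]=\hbar\,\partial_tg$, and similarly for $x$ and $y$.

For $j\in\ZZ$ let $U^j$ and $J^j$ be the ultraproducts over $p$ of $U_{k_0+j}$ and $J_{k_0+j}$. Let $O$ be the $t$-adic completion of the ultraproduct of the local rings. It is a discrete valuation ring containing $\QQ$, and the three derivations extend to it. The $U^j$ and $J^j$ are $O$-modules of bounded length. Thus $U=\bigoplus_jU^j$ is a module over the algebra generated by $O$, $\xi_t,\xi_x,\xi_y$ and a central element $\hbar$, with the relations above and $\hbar^2=0$. For each $j$, the index $k_0+j$ is not exceptional for almost all $p$. Hence $\ker\hbar=\hbar U$ and $U/\hbar U=\bigoplus_jJ^j$.

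Now invert $\xi_x$. This is an exact Ore localization, since $\mathrm{ad}\,\xi_x$ is nilpotent. The module $\overline U=(U/\hbar U)[\xi_x^{-1}]$ is generated by $J^0$ over the noetherian ring $O[\xi_t,\xi_x^{\pm1},\xi_y]$. So Theorem \ref{thm:gabber} applies to $U[\xi_x^{-1}]$, and the radical $\mathfrak a$ of the annihilator of $\overline U$ is closed under the bracket.

The ideal $\mathfrak a$ contains $t$. The degree zero part of $\overline U$ has finite length, so $\xi_t/\xi_x$ acts on $\overline U$ as an element integral over $O$. Hence $\mathfrak a$ also contains a monic polynomial in $\xi_t$. Bracketing with $t$ is, up to sign, differentiation with respect to $\xi_t$. By repeating it we find a non-zero integer in $\mathfrak a$. So $\overline U=0$, and a power of $\xi_x$ annihilates $J^0$. The same argument applies to $\xi_y$.
\end{proof}

For an integral surface $S\subset X$, let $\mathfrak p_S\subset\Sym(T)$ be the homogeneous ideal of the closure in $T^*X$ of the conormal bundle of the smooth locus of $S$. At the generic point of $S$ it equals $(t,\xi_x,\xi_y)$. The graded pieces $\kn_{S,j}$ of $\Sym(T)/\mathfrak p_S$ are torsion-free sheaves of rank one on $S$.

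\begin{lem}\label{lem:nash} For every $\eta>0$ there is a constant $C$ such that, for almost all $p$,
\[
h^2(X_p,\kn_{S,j}(m))\leq(v(S)+\eta)\frac{j^2}{2}+C\qquad\mbox{for all }j,m\geq0.
\]
\end{lem}

\begin{proof} There is a map $\kn_{S,j}\to\kn_{S,j}(m)$ with small cokernel, so we may take $m=0$. Let $\widehat S=\mathrm{Proj}_X(\Sym(T)/\mathfrak p_S)$ be the Nash blow-up of $S$, and let $g:Y\to\widehat S$ be a resolution. Then $N=g^*\ko_{\widehat S}(1)$ is the normal sheaf of $Y\to X$. By \eqref{eq:vol} there is a smooth very ample curve $A\subset Y$ with $(-N\cdot A)_+^2/A^2<v(S)+\eta$. We reduce all these data modulo $p$.

For $j$ larger than a constant, $h^2(\kn_{S,j})=h^2(\ko_{\widehat S}(j))$. The cone of $\ko_{\widehat S}\to Rg_*\ko_Y$ is a fixed complex supported in dimension at most one. So
\[
h^2(\kn_{S,j})\leq h^2(Y,N^j)+O(j)=h^0(Y,K_Y-jN)+O(j).
\]
Restricting repeatedly to $A$, we obtain
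\[
h^0(Y,K_Y-jN)\leq\sum_{i\geq0}\bigl((K_Y-jN)\cdot A-iA^2+1\bigr)_+\leq\frac{(-N\cdot A)_+^2}{A^2}\,\frac{j^2}{2}+O(j).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:sum} We have $\sum_{k\geq k_0}h(J_k)\leq\frac{\gamma}{6}\,cp^3+o(p^3)$.
\end{lem}

\begin{proof} The two-dimensional components of the support of $J_{k_0}$ have bounded total degree. So they are the reductions of finitely many integral surfaces $S_i\subset X$. Let $\ell_{i,k}$ be the length of $J_k$ at the generic point of the reduction of $S_i$, and choose $l$ as in Lemma \ref{lem:nilp} for all the $S_i$.

Filter $\bigoplus_{k\geq k_0}J_k\otimes L'^{-1}$ by multiplying successively by the factors of $\prod_i\mathfrak p_{S_i}^{3l}$. By Lemma \ref{lem:nilp}, the last term is small in every degree. Each of the other subquotients $\Pi$ is a module over some $\Sym(T)/\mathfrak p_{S_i}$. The ideals involved are fixed, and $J_{k_0}\otimes L'^{-1}$ is a quotient of a sum of copies of $\ko(n-ak_0)$. So there is a constant $C_0$ such that $\Pi$ is generated by copies of $\ko(m)$, with $m=n-ak_0-C_0$, placed in degrees at least $k_0$. We have $m\geq0$ by the choice of $k_0$.

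Thus $\Pi_k$ is a quotient of a sum of sheaves $\kn_{S_i,j}(m)$ with $j\leq k-k_0$. If $\Pi_k$ has rank $\rho$ on $S_i$, then $\rho$ of these summands map to it with small cokernel. Lemma \ref{lem:nash} now gives
\begin{equation}\label{eq:Jk}
h(J_k)\leq\sum_i\ell_{i,k}\Bigl((v(S_i)+\eta)\frac{(k-k_0)^2}{2}+C\Bigr).
\end{equation}

At the generic point of $S_i$, the elements $\xi_x^l$, $\xi_y^l$ and $\xi_t^p$ all annihilate $J_{k_0}$. So $\ell_{i,k}=0$ for $k\geq k_0+p+2l$, and $\xi_t:J_k\to J_{k+1}$ is surjective for $k\geq k_0+2l$. In the latter range $\ell_{i,k}$ does not increase with $k$, and Chebyshev's sum inequality yields
\[
\sum_{k\geq k_0}\ell_{i,k}\frac{(k-k_0)^2}{2}\leq\Bigl(\frac{p^2}{6}+O(p)\Bigr)\sum_{k\geq k_0}\ell_{i,k}+O(1).
\]
Finally, $v(S_i)\leq\gamma H^2\cdot S_i$ and $\sum_{i,k}\ell_{i,k}\,H^2\cdot S_i=\sum_{k\geq k_0}\delta_k\leq pc$. Summing \eqref{eq:Jk} over $k$ gives the bound $(\gamma+\eta)cp^3/6+O(p^2)$, and $\eta>0$ was arbitrary.
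\end{proof}

\subsection{The remaining steps}\label{subsec:bulk}~

\medskip

Boundedly many of the $G_k$ are still unaccounted for. They are handled by the following lemma.

\begin{lem}\label{lem:bulk} Let $K\to A\to G$ be a distinguished triangle, where $G\in\Coh^{pB}(X_p)$, $A$ is a sheaf with $\mu^-(A)\geq ps$, and $K$ is a sheaf of bounded rank with $\mu^-(K)>0$. Put $\psi=\tilde c-ps\,r$. Then
\[
h(G)\leq h(A)+\frac{p^2s^2}{6}\,\psi(G)+O(p^2).
\]
\end{lem}

\begin{proof} We have $h(G)\leq h(A)+\dim\Hom(K,L'\otimes\omega_{X_p})$. Let $K^+\subseteq K$ be the largest subsheaf with $\mu^->ps$. Let $K_i$ be the Harder--Narasimhan factors of $K^-=K/K^+$, so that $0<\mu(K_i)\leq ps$. We apply (P2) to the duals of all the torsion-free factors of $K$. Up to $O(p^2)$, this bounds $\dim\Hom(K,L'\otimes\omega_{X_p})$ by
\[
\sum_i\frac{r(K_i)}{6}(ps-\mu(K_i))^3\leq\frac{p^2s^2}{6}\sum_ir(K_i)(ps-\mu(K_i))=-\frac{p^2s^2}{6}\,\psi(K^-).
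\]
Let $G'=\cone(K^+\to A)$. Then $\kh^0(G')$ is a quotient of $A$, and $\kh^{-1}(G')\subseteq\kh^{-1}(G)$. Hence $\psi(G')\geq0$, and $-\psi(K^-)=\psi(G)-\psi(G')\leq\psi(G)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}] We claim that
\begin{equation}\label{eq:claim}
h(G_k)\leq\frac{p^2s^2}{6}\,\psi(G_k)+O(p^2)
\end{equation}
whenever $k\leq k_1+b$ or $k$ is exceptional.

If $k\leq k_1+b$, apply Lemma \ref{lem:bulk} with $K=\gr_kW^+$ and $A=\gr_kM$. Here $h(A)=h^2(\Sym^k(T)(n))=0$ by Serre vanishing.

If $k>k_1+b$ is exceptional, choose $j\in[1,b]$ such that $k'=k-j$ is not. Put $A=T^{\otimes j}\otimes G_{k'}=T^{\otimes j}\otimes J_{k'}$, and let $K$ be the fibre of the map $A\to G_k$ given by Lemma \ref{lem:filt}(i). Thus $K$ is the complex
\[
T^{\otimes j}\otimes\gr_{k'}W^+\to\gr_kW^+\oplus(T^{\otimes j}\otimes\gr_{k'}M)\to\gr_kM,
\]
placed in degrees $-1,0,1$. The first map is injective and the second is surjective. So $K$ is a sheaf, of rank $\rk V_k<b$. It is a quotient of an extension of $\gr_kW^+$ by $\kk\otimes L$, where $\kk=\ker(T^{\otimes j}\otimes\Sigma_{k'}\to\Sigma_k)$.

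The sheaf $\kk$ is a quotient of $\ker(T^{\otimes k}\to\Sigma_k)$. This kernel is in turn an extension of $\ker(\Sym^k(T)\to\Sigma_k)$ by $\ker(T^{\otimes k}\to\Sym^k(T))$. The former is zero or a quotient of $F^*T\otimes T^{\otimes(k-p)}$, and the latter is a quotient of a sum of copies of $T^{\otimes k}$. By (P1) we conclude that $\mu^-(K)>0$. Since $h(A)=O(p^2)$ by Lemma \ref{lem:crude}, Lemma \ref{lem:bulk} gives \eqref{eq:claim}.

For all other $k$, the complex $G_k=J_k$ is a torsion sheaf, so $\psi(G_k)\geq0$. By Lemmas \ref{lem:crude} and \ref{lem:sum}, these indices contribute at most $\gamma cp^3/6+o(p^3)$ to $\sum h(G_k)$. Since $\sum_k\psi(G_k)=p(c-sr)$, we obtain
\[
h(F^*Q)\leq\sum_kh(G_k)\leq\frac{s^2}{6}(c-sr)p^3+\frac{\gamma}{6}\,cp^3+o(p^3).\qedhere
\]
\end{proof}

\section{The inequality}\label{sec:proof}

We now return to characteristic zero. We first use the functions $\hh^2$ to induce a family of torsion classes in $\Coh^B(X)$, and then deduce Theorem \ref{thm:main} from the resulting filtrations.

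\subsection{Induced torsion classes}\label{subsec:torsion}~

\medskip

\begin{definition} For $s\geq0$ put $\lambda_s=\frac{s^2}{2}c-\frac{s^3}{6}r+\frac{\gamma}{6}c$. For $\tau\geq0$, let $\kt_\tau\subseteq\Coh^B(X)$ consist of the objects all of whose quotients $Q$ satisfy
\[
\hh^2(Q,s)\leq\lambda_s(Q)\qquad\mbox{for }0\leq s\leq\tau.
\]
\end{definition}

The class $\kt_\tau$ is closed under quotients and extensions, and it decreases as $\tau$ grows. It contains the small sheaves. By Lemma \ref{lem:hh}(iv), $\kt_0$ contains every object with $c=0$.

\begin{prop}\label{prop:sub} Let $G\in\Coh^B(X)$ and $0\leq\tau<\tau'$. If $\hh^0(G,\tau')\neq0$, then $G$ has a non-zero subobject in $\kt_\tau$.
\end{prop}

\begin{proof} Let $L=L_p(B+\tau'H)$. By adjunction there is a non-zero map $F_!L\to G_p$ for almost all $p$. Let $I_p^\circ$ and $R_p$ be its image and its cokernel in $\Coh^B(X_p)$. Fix $P\to G$ as in Remark \ref{rmk:pres}. We claim that the sheaves $U_{R_p}^{\vee\vee}$ are bounded.

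There is an exact sequence of sheaves
\begin{equation}\label{eq:U}
(U_G)_p\to U_{R_p}\to\kh^0(I_p^\circ)\to0.
\end{equation}
The last term is a quotient of $F_!L$, and $0\leq c(\kh^0(I_p^\circ))\leq c(G)$. By \eqref{eq:slope} its rank is bounded. Since also $0\leq c(R_p)\leq c(G)$, the sheaves $U_{R_p}$ have bounded rank and degree. Their $\mu^+$ is bounded above by Remark \ref{rmk:pres}. As $\chi_2\geq0$ on small sheaves, by (P3) it remains to bound $\chi_2(U_{R_p})$ from below.

We have $H^i(F_!L(m-i))=H^i(L\otimes\omega_{X_p}^{1-p}(p(m-i)))$. By Serre vanishing, this is zero for $i>0$ and some $m$ independent of $p$. So $F_!L(m)$ is globally generated, and we may assume the same for $U_G(m)$. By \eqref{eq:U}, $U_{R_p}$ is an extension of two sheaves $A$ of bounded rank and degree with $A(m)$ globally generated.

Such a sheaf $A$ receives a map from a bounded number of copies of $\ko(-m)$ with small cokernel. Indeed, $\rk A$ sections leave a torsion cokernel of bounded degree, and each further section can be chosen to lower that degree. The kernel $A'$ of this map has bounded rank and degree. Its restriction to a general smooth $Y\in|H|$ lies in a sum of copies of $\ko_Y(-m)$, so all the Harder--Narasimhan slopes of $A'|_Y$ are bounded. By (P2), $\chi_2(A')\leq h^0(A'|_Y)+h^2(A'|_Y)$ is bounded above. Hence $\chi_2(A)$ is bounded below, and the claim is proved.

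It follows that the maps $G_p\to R_p^\sharp$ are the reductions of a surjection in $\Coh^B(X)$. Let $I\subseteq G$ be its kernel. Then $I_p$ contains $I_p^\circ\neq0$, with small quotient.

Let $Q$ be a quotient of $I$. The image of $I_p^\circ$ in $Q_p$ is a quotient of $F_!L$, and its cokernel is small. So this image has the same $r$ and $c$ as $Q$, and the $H^2$ of its twisted Frobenius pull-back surjects onto that of $Q_p$. Proposition \ref{prop:key} gives $\hh^2(Q,s)\leq\lambda_s(Q)$ for $0<s<\tau'$, and the case $s=0$ follows by continuity. Therefore $I\in\kt_\tau$.
\end{proof}

\begin{prop}\label{prop:one} Let $B$ be rational, $G\in\Coh^B(X)$, $\tau_0>0$ and $\delta\geq0$. Assume that $\hh^0(G,\tau_0)=0$, and that $d\leq\delta$ on all subobjects of $G$. Then there is a subobject $A\subseteq G$ with
\[
e(A)\leq\frac{\gamma}{6}\,c(A)+\tau_0\delta,
\]
such that $\hh^0(G/A,0)=0$ and $G/A$ has no non-zero subobject with $c=0$.
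\end{prop}

\begin{proof} As $\Coh^B(X)$ is noetherian, $G$ has a largest subobject $A_\tau$ in $\kt_\tau$, and $G/A_\tau$ has no non-zero subobject in $\kt_\tau$. We take $A=A_0$. The two assertions about $G/A$ follow from Proposition \ref{prop:sub} and continuity, and from the fact that $\kt_0$ contains the objects with $c=0$.

The decreasing family $A_\tau$, for $0\leq\tau\leq\tau_0$, takes finitely many values. Indeed, by noetherianity it is constant on some interval $(0,\eta]$. For $\tau\geq\eta$ we have
\[
0\leq c(A_\tau)\leq c(G),\qquad r(A_\tau)\geq-r(\kh^{-1}(G)),\qquad\lambda_\eta(A_\tau)\geq0.
\]
So the pair $(r,c)$ takes finitely many values. If it agrees for $\tau>\tau'$, then $A_{\tau'}/A_\tau$ is small. It thus lies in $\kt_\tau$, and so it vanishes.

Let $A^0\subsetneq\dots\subsetneq A^m=A$ be the values, where $A^0=A_{\tau_0}$. For $i\geq1$ let $\tau_i=\sup\{\tau:A_\tau=A^i\}$. By continuity $A^i\in\kt_{\tau_i}$, so $\tau_0>\dots>\tau_m\geq0$. Put $Q_0=A^0$ and $Q_i=A^i/A^{i-1}$. Then $\hh^2(Q_i,\tau_i)\leq\lambda_{\tau_i}(Q_i)$.

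Moreover $\hh^0(Q_i,\tau_i)=0$. For $i=0$ this follows from the assumption and Lemma \ref{lem:hh}(iv). For $i\geq1$, the object $Q_i$ has no non-zero subobject in $\kt_\tau$ when $\tau>\tau_i$, and we use Proposition \ref{prop:sub} and continuity.

Lemma \ref{lem:hh}(ii) now shows that $e-\tau_id+\frac{\tau_i^2}{2}c-\frac{\tau_i^3}{6}r\leq\lambda_{\tau_i}$ on $Q_i$. In other words,
\[
e(Q_i)\leq\tau_i\,d(Q_i)+\frac{\gamma}{6}\,c(Q_i).
\]
We conclude by summing over $i$, because with $\tau_{m+1}=0$ we have
\[
\sum_i\tau_i\,d(Q_i)=\sum_i(\tau_i-\tau_{i+1})\,d(A^i)\leq\tau_0\delta.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:end}~

\medskip

We apply Proposition \ref{prop:one} twice, the second time after dualizing.

\begin{prop}\label{prop:two} Let $B$ be rational, and let $E\in\Coh^B(X)$ have $c(E)>0$ and be $\nu_{\alpha,B}$-semistable for all small $\alpha>0$. Assume that $\hh^0(E,\tau_0)=\hh^2(E,-\tau_0)=0$ for some $\tau_0>0$. Then
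\[
e(E)\leq\frac{\gamma}{6}\,c(E)+2\tau_0|d(E)|.
\]
\end{prop}

\begin{proof} Put $\delta=|d(E)|$. By semistability and Theorem \ref{thm:tilt}(i), all subobjects of $E$ satisfy $d-\alpha^2r/2\leq\nu_{\alpha,B}(E)\,c$. Letting $\alpha\to0$, we see that they satisfy $d\leq\delta$. Let $A\subseteq E$ be given by Proposition \ref{prop:one}, and let $R=E/A$.

For small $\alpha$, the Harder--Narasimhan factors of $R$ have finite slope, at least $\nu_{\alpha,B}(E)$. By Theorem \ref{thm:tilt}(ii), $\DD(R)$ is an iterated extension of semistable objects of $\Coh^{-B}(X)$ of slope at most $-\nu_{\alpha,B}(E)$, and of finite length sheaves placed in degree $1$. Truncation gives a triangle
\[
R'\to\DD(R)\to Z[-1],
\]
with $R'\in\Coh^{-B}(X)$ and $Z$ a sheaf of finite length $z$. No semistable object of slope greater than $-\nu_{\alpha,B}(E)$ has a non-zero map to $\DD(R)$, and so none has a non-zero map to $R'$. Letting $\alpha\to0$ again, we get $d\leq\delta$ on all subobjects of $R'$. Here the invariants are computed with $-B$, so that $c(R')=c(R)$ and $e(R')=e(R)+z$.

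By Lemma \ref{lem:hh},
\begin{align*}
\hh^0_{-B}(R',\tau_0)&\leq\hh^2_B(R,-\tau_0)\leq\hh^2_B(E,-\tau_0)+\hh^3_B(A,-\tau_0)=0,\\
\hh^2_{-B}(R',0)&\leq\hh^0_B(R,0)+z=z.
\end{align*}
So Proposition \ref{prop:one} applies to $R'$ and gives a subobject $A'$. For the quotient we have
\[
e(R'/A')\leq\hh^2_{-B}(R'/A',0)\leq\hh^2_{-B}(R',0)+\hh^3_{-B}(A',0)\leq z.
\]
Hence $e(R)\leq e(A')\leq\frac{\gamma}{6}c(R)+\tau_0\delta$. We conclude by adding the bound for $e(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}] We reduce to $\alpha=0$, following \cite[Sect.\ 5]{BMS} and \cite{BMSZ}. Write $B=D_0/q+\beta H$, and put
\[
\Phi=e-\frac{\alpha^2+\gamma}{6}\,c.
\]
Suppose that some $E$ is semistable of slope $0$ at a point $(\beta_0,\alpha_0)$, with $\Phi(E)>0$. The discriminant $\overline\Delta$ does not depend on $\beta$, and it takes discrete non-negative values on such objects. So we may choose $E$ and $(\beta_0,\alpha_0)$ with $\overline\Delta(E)$ minimal.

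Let $\alpha$ decrease to $0$ along the branch of the curve $d(E)=\alpha^2r(E)/2$ through $(\beta_0,\alpha_0)$, and let $(\overline\beta,0)$ be the end point. Then $\Phi(E)$ does not decrease. This is clear if $r=0$, as $\beta$ is then constant. If $r\neq0$, it follows from
\[
\frac{\mathrm d\beta}{\mathrm d\alpha}=-\frac{\alpha r}{c},\qquad\frac{\mathrm d\Phi}{\mathrm d\alpha}=-\frac{\alpha}{6c}\bigl(2\overline\Delta+\gamma r^2\bigr)\leq0.
\]
Since $\Phi$ is additive, Theorem \ref{thm:tilt}(iii) and the minimality of $\overline\Delta(E)$ show that $E$ stays semistable along the branch.

The semicircles with their tops on this branch fill the open half-disc with centre $(\beta_0,0)$ and radius $\alpha_0$. So $E$ is semistable on that half-disc. We have $c(E)>0$ there, because $c^2=\overline\Delta+\alpha_0^2r^2$ at $\beta_0$. Choose rational numbers $\beta_n\in(\beta_0-\alpha_0,\beta_0+\alpha_0)$ converging to $\overline\beta$.

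The object $E$ has no non-zero small subobject. By Lemma \ref{lem:hh}(v), a single $\tau_0$ therefore satisfies the assumptions of Proposition \ref{prop:two} for all the $\beta_n$. At $\overline\beta$ we have $d(E)=0$. Passing to the limit in Proposition \ref{prop:two}, we obtain $\Phi(E)\leq0$ at $(\overline\beta,0)$. This is a contradiction.
\end{proof}

\section{Calabi--Yau threefolds}\label{sec:CY}

In this section we compute $\gamma$ in examples. All the threefolds in Theorems \ref{thm:list} and \ref{thm:toric} have numerically trivial canonical class, so Theorem \ref{thm:main} applies to every polarization on them.

Given $S\subset X$, we choose $f:Y\to X$ as in Section \ref{subsec:vol}. We write $N=N_f$ and $\kk=\ker(f^*T\to N)$. A big class on $Y$ has positive degree on every non-zero nef class. So $v(S)=0$ as soon as $N\cdot\Gamma\geq0$ for one nef class $\Gamma\not\equiv0$. This happens in particular in the following two cases:
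\begin{itemize}
\item[(a)] some vector field on $X$ is not tangent to $S$;
\item[(b)] $S$ is swept out by a family of curves on which $T$ is nef.
\end{itemize}
Moreover, normal sheaves are compatible with \'etale covers. Hence the vanishing of $\gamma$ passes to \'etale quotients.

\subsection{Hypersurfaces}\label{subsec:hyp}~

\medskip

We use the fact that a nef vector bundle on a surface has $c_2\geq0$ (see \cite[Sect.\ 8.2]{Laz}).

\begin{prop}\label{prop:hyp} Let $X$ be a smooth projective divisor in a smooth fourfold $Z$. If $T_Z|_X$ is nef and $\ko_X(X)$ is ample, then $v(S)=0$ for all $S\subset X$.
\end{prop}

\begin{proof} The bundle $\kq=f^*T_Z/\kk$ is nef, and it is an extension of $f^*\ko_X(X)$ by $N$. Hence $N\cdot f^*\ko_X(X)=c_2(\kq)\geq0$.
\end{proof}

The tangent bundle of a homogeneous fourfold is globally generated. On the smooth locus of a well-formed weighted projective space, the tangent bundle is a quotient of $\bigoplus\ko(w_i)$, where the $w_i$ are the weights. This proves Theorem \ref{thm:list}(i).

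\begin{proof}[Proof of Theorem \ref{thm:toric}] Let $Z$ be the ambient toric variety. By \cite{Ba}, $X$ lies in the smooth locus of $Z$ and is transverse to all torus orbits. The invariant vector fields therefore give a surjection $\ko_X^{\oplus4}\to\ko_X(X)$. Its kernel $\kf$ maps to $T$, isomorphically over the open orbit.

Suppose that $S$ meets the open orbit. Then $f^*\kf\to N$ is non-zero. After blowing up $Y$, its image is a line bundle $N'\subseteq N$. The quotient of $\ko_Y^{\oplus4}$ by $\ker(f^*\kf\to N')$ is a globally generated extension of $f^*\ko_X(X)$ by $N'$. Taking $c_2$, we get
\[
N\cdot f^*\ko_X(X)\geq N'\cdot f^*\ko_X(X)\geq0.
\]
The class $f^*\ko_X(X)$ is nef. It is non-zero because the map from $Z$ to its anticanonical model is an isomorphism on the open orbit. So $v(S)=0$.

Every other surface is a boundary component $D$. It is smooth, and by adjunction its conormal bundle is $\omega_D^{-1}$.
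\end{proof}

For instance, take the resolved octic in $\PP(1,1,2,2,2)$. All the boundary components are nef except for the exceptional divisor, which is the product of $\PP^1$ with a curve of genus three. So $\gamma=0$, although this threefold has a divisorial contraction.

\subsection{Fibrations}\label{subsec:fib}~

\medskip

Let $X\to C$ be a fibration over a curve whose general fibre has nef tangent bundle. Then $T$ is nef on a general fibre. By (b), $v(S)=0$ for all surfaces which dominate $C$. Smooth fibres have trivial normal bundle, so only components of singular fibres can contribute to $\gamma$.

Now let $X=S_1\times_{\PP^1}S_2$ be one of Schoen's threefolds. Its general fibre over $\PP^1$ is an abelian surface. Since $X$ is smooth, over each point of $\PP^1$ one of the two elliptic fibres is smooth. So every component of a singular fibre is swept out by smooth elliptic fibres of one of the projections $X\to S_i$. On these curves $T$ is an extension of trivial bundles, and (b) applies again. This proves Theorem \ref{thm:list}(ii).

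Finally, suppose that $K_X\equiv0$ and that $\pi_1(X)$ is infinite. By the Beauville--Bogomolov decomposition, $X$ is an \'etale quotient of an abelian threefold or of the product of a K3 surface with an elliptic curve. In the first case (a) applies to all surfaces. In the second case, a surface either satisfies (a) for the vector field along the elliptic curve, or is a union of its orbits and satisfies (b). This completes the proof of Theorem \ref{thm:list}.

\subsection{Further examples}\label{subsec:further}~

\medskip

We end with a general bound for $\gamma$ and with the example which tests the constant in Theorem \ref{thm:main}.

\subsubsection{Picard rank one} Let $X\subset\PP^m$ have $K_X\equiv0$, and let $H$ be the hyperplane class. The bundle $N_{X/\PP^m}(-1)$ has $c_1=4H$ and $c_2=10H^2-c_2(X)$. The globally generated bundle $(f^*T_{\PP^m}/\kk)(-1)$ is an extension of its pull-back by $N(-1)$. Taking $c_2$, we find
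\[
4\,f^*H\cdot N\geq(c_2(X)-6H^2)\cdot S.
\]
If $X$ has Picard rank one, then \eqref{eq:vol} with $A=f^*H$ gives
\[
\gamma(X,H)\leq\frac1{16}\Bigl(6-\frac{c_2(X)\cdot H}{H^3}\Bigr)_+^2.
\]

\subsubsection{Toric threefolds} On a smooth projective toric threefold $T$ is generically generated by its sections, so Theorem \ref{thm:main} applies. By (a), $\gamma$ is the maximum of $\vol(-D|_D)/(H^2\cdot D)$ over the invariant prime divisors $D$.

Consider, as in \cite{Sc,MS}, the blow-up of $\PP^3$ at a point. Let $D$ be the exceptional divisor and $h$ the pull-back of the hyperplane class, and take $H=kh-D$ with $k\geq2$. The other invariant divisors are nef, so $\gamma=1$. For $B=-D/2$, the sheaf $\ko_D$ has $(r,c,d,e)=(0,1,0,1/24)$.

On a wall of radius $\alpha$ for $\ko_D$, the subobject and the quotient have non-zero rank. The inequality $\overline\Delta\geq0$ then gives $1\geq2\alpha H^3$. So $\ko_D$ is semistable for $\alpha\geq1/(2H^3)$, and this bound tends to zero as $k$ grows. Theorem \ref{thm:main} would therefore be false with $\theta\gamma$ in place of $\gamma$, for any $\theta<1/4$.

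\end{document}
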